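\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Hc}{\nabla^2_{\C}}
\newcommand{\Lc}{\Delta_{\C}}
\newcommand{\Eu}{\mathrm E}
\newcommand{\Lop}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand*\diff{\mathop{}\!\mathrm{d}}

\title{Complex transport potentials, Gaussian correlation, and pseudoconvex sets}
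\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Royen's Gaussian correlation inequality states that symmetric convex sets are positively correlated. We prove that for the complex Gaussian measure convexity can be replaced by pseudoconvexity: any two balanced pseudoconvex domains in $\C^n$ are positively correlated, and they are independent only when they depend on orthogonal sets of variables. The proof rests on a trace bound and a contraction theorem for a complex counterpart of the Brenier potential, modelled on theorems of De Philippis--Shenfeld and of Caffarelli. As consequences we obtain a plurisubharmonic form of Harg\'e's inequality, a Khatri--\v Sid\'ak inequality for homogeneous polynomials, and a correlation inequality for holomorphic Gaussian chaos.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Gaussian correlation without convexity}
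Correlation inequalities are among the basic tools of Gaussian analysis. The central one was conjectured for several decades before Royen proved it; see also \cite{LM}.

\begin{theorem}[Royen \cite{Roy}]
\label{thm:Royen}
If $\mu$ is a centered Gaussian measure on $\R^n$ and $K,L$ are symmetric convex sets, then $\mu(K\cap L)\ge\mu(K)\mu(L)$.
\end{theorem}

Two easier statements of the same kind were known earlier. Hu \cite{Hu} showed that an even convex function is positively correlated with every convex function, and Harg\'e \cite{Har} showed that an even log-concave function is negatively correlated with every convex function. More recently E.~Milman \cite{Mil} gave a second proof of Theorem \ref{thm:Royen}. Nakamura and Tsuji \cite{NT} extended it to centered convex sets and found the cases of equality, and it was strengthened further in \cite{MNT}. All of these results require convexity. On $\C^n$ there is a much weaker notion of convexity, which goes together with a larger symmetry group.

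\begin{definition}
\label{def:balanced}
A function $f$ on $\C^n$ is \emph{circled} if $f(e^{i\theta}z)=f(z)$ for all $\theta\in\R$. A nonempty open set $K\subset\C^n$ is a \emph{balanced domain} if $\zeta K\subset K$ for all $\zeta\in\C$ with $|\zeta|\le1$. Such a domain is \emph{pseudoconvex} if its Minkowski functional $h_K(z):=\inf\{t>0:z\in tK\}$ is plurisubharmonic (psh).
\end{definition}

This agrees with the usual notion of pseudoconvexity \cite{JP}. In particular, the balanced pseudoconvex domains are exactly the nonempty sets $\{U<t\}$ with $U$ circled and psh, and they are closed under finite intersections. They include the unit balls of complex norms. They also include many sets that are far from convex, such as $\{|P|<1\}$ for a homogeneous polynomial $P$, or the set of matrices with spectral radius less than one. Throughout,
\[
\diff\gamma:=\pi^{-n}e^{-|z|^2}\diff z
\]
is the standard Gaussian measure on $\C^n$. Motivated by a moment inequality of Arias-de-Reyna \cite{AdR}, Barthe and Cordero-Erausquin found the complex form of Hu's inequality.

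\begin{theorem}[Barthe--Cordero-Erausquin \cite{BC}]
\label{thm:BC}
Let $f,g$ be psh functions on $\C^n$ which are locally square integrable and bounded in absolute value by $e^{c|z|^{2-\epsilon}}$ near infinity. If $f$ is circled, then $\int fg\diff\gamma\ge\int f\diff\gamma\int g\diff\gamma$.
\end{theorem}

A bounded psh function on $\C^n$ is constant, so Theorem \ref{thm:BC} does not apply to indicators of sets. It leaves open whether the inequalities of Harg\'e and Royen have complex forms as well. To our knowledge this was unknown even for the sublevel sets of two homogeneous polynomials. Our main result settles the question.

\begin{theorem}[Correlation of pseudoconvex sets]
\label{thm:main}
Let $K,L\subset\C^n$ be balanced pseudoconvex domains. Then
\begin{equation}
\label{eq:main}
\gamma(K\cap L)\ge\gamma(K)\gamma(L).
\end{equation}
Equality holds if and only if there is a complex subspace $F\subset\C^n$ such that $K+F^\perp=K$ and $L+F=L$.
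\end{theorem}

By taking preimages, \eqref{eq:main} extends to the image of $\gamma$ under any complex linear map, that is, to every centered complex Gaussian measure.

\begin{remark}[The hypotheses are needed]
Two sets whose complements are disjoint and have positive measure violate \eqref{eq:main}. The sets $\{\Rea z^2<1\}$ and $\{\Rea z^2>-1\}$ in $\C$ therefore show that the circle symmetry cannot be weakened to the symmetry $z\mapsto-z$. The complements of $\{|z_1|\ge\max(1,2|z_2|)\}$ and $\{|z_2|\ge\max(1,2|z_1|)\}$ in $\C^2$ are balanced domains, and they show that pseudoconvexity cannot be dropped.
\end{remark}

The existing proofs of Theorem \ref{thm:Royen} do not seem to reach Theorem \ref{thm:main}. Royen's argument starts by writing the sets as intersections of slabs. The arguments of \cite{Mil,NT} use that log-concavity is preserved by convolution, and the psh version of this fact is false.\footnote{On $\C$, let $e^{-U}$ be the convolution of $\gamma$ with $|z|^{-1}=e^{-\log|z|}$. Then $U(z)=\log|z|-\frac14|z|^{-2}+O(|z|^{-4})$ at infinity. So $U$ is not a convex function of $\log|z|$, and hence it is not subharmonic.} We use transport instead.

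\subsection{The Laplacian of the complex transport potential}
\label{subsec:potential_intro}
Our model is the following pair of estimates, which we quote for a Gaussian target.

\begin{theorem}[De Philippis--Shenfeld \cite{DS}, Caffarelli \cite{Caf}]
\label{thm:real}
Let $e^{-V}\diff x$ be a probability measure on $\R^n$ with $V$ smooth, let $\nabla\Phi$ be the Brenier map from it to the standard Gaussian measure, and let $\alpha,\kappa>0$.
\begin{enumerate}[(i)]
\item If $\Delta V\le\alpha n$, then $\Delta\Phi\le\sqrt\alpha\,n$.
\item If $\nabla^2V\succeq\kappa\Id$, then $\nabla^2\Phi\succeq\sqrt\kappa\Id$.
\end{enumerate}
\end{theorem}

Part (ii) is Caffarelli's theorem for the inverse map. The idea behind part (i), which is from \cite{DS}, is to sum the twice differentiated Monge--Amp\`ere equation over all directions and to apply the maximum principle to the trace. By convexity the trace then controls the whole Hessian, and in particular its determinant. We carry this idea over to a complex Monge--Amp\`ere equation. For a smooth real function $f$ on $\C^n$, write $f_j=\partial f/\partial z_j$ and $f_{\bar k}=\partial f/\partial\bar z_k$, and set
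\[
\Hc f:=(f_{j\bar k})_{j,k=1}^n,\qquad \Lc f:=\Tr\Hc f=\tfrac14\Delta f,\qquad \Eu f:=\Rea\sum_{j=1}^nz_jf_j .
\]
Thus $\Eu=\frac12\,x\cdot\nabla$ in real coordinates.

\begin{definition}
\label{def:potential}
A function $V$ on $\C^n$ is \emph{admissible} if it is smooth and circled, $\int e^{-V}\diff z=1$, and $V-\lambda|z|^2$ is constant outside some ball for some $\lambda>0$. A \emph{complex transport potential} of $e^{-V}$ is a smooth circled function $\varphi$ with $\Hc\varphi\succ0$ and
\begin{equation}
\label{eq:MA}
\MA(\varphi):=\pi^{-n}\det(\Hc\varphi)\,e^{-\Eu\varphi}=e^{-V}.
\end{equation}
\end{definition}

For example, $\MA(|z|^2)$ is the density of $\gamma$. The function $\Eu\varphi$ is the moment map of the circle action for the K\"ahler form $i\partial\bar\partial\varphi$. Equations of this type were studied on compact manifolds by Zhu \cite{Zhu}, and by Berman and Witt Nystr\"om \cite{BW}, who interpreted them as complex optimal transport. Indeed, if $\varphi$ depends only on the variables $\log|z_j|^2$, then in these variables \eqref{eq:MA} is the Brenier equation with a product of exponential laws as target.

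\begin{theorem}[Trace bound and contraction]
\label{thm:potential}
If $V$ is admissible, then $e^{-V}$ has a complex transport potential $\varphi$ such that, for all $\alpha,\kappa>0$:
\begin{enumerate}[(i)]
\item if $\Lc V\le\alpha n$, then $\Lc\varphi\le\alpha n$;
\item if $\Hc V\succeq\kappa\Id$, then $\Hc\varphi\succeq\kappa\Id$.
\end{enumerate}
\end{theorem}

Both bounds are attained when $e^{-V}$ is a dilate of $\gamma$. The trace bound is the foundation of the proof: it is the a priori estimate from which $\varphi$ is constructed, and it supplies the growth control needed for (ii).

Let us explain how Theorem \ref{thm:potential} leads to correlation. Let $U$ be smooth, circled and psh, and equal to $|z|^2$ plus a constant near infinity. Put $Z_U:=\int e^{-U}\diff\gamma$. The theorem shows that the probability measure $e^{-U}\diff\gamma/Z_U$ has a potential $|z|^2+g_U$, where $g_U$ is \emph{psh} and has bounded Laplacian. Equation \eqref{eq:MA} becomes
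\begin{equation}
\label{eq:representation}
\frac{e^{-U}}{Z_U}=\det(\Id+\Hc g_U)\,e^{-\Eu g_U}.
\end{equation}
Let $W$ be a second such function. The total mass of $\MA(|z|^2+g_U+g_W)$ is one (Lemma \ref{lem:mass}), and $\det(\Id+S+T)\le\det(\Id+S)\det(\Id+T)$ for $S,T\succeq0$ (Lemma \ref{lem:det}). Hence
\begin{equation}
\label{eq:key}
1=\int\det(\Id+\Hc g_U+\Hc g_W)\,e^{-\Eu g_U-\Eu g_W}\diff\gamma\le\frac1{Z_UZ_W}\int e^{-U-W}\diff\gamma .
\end{equation}
Letting $e^{-U}\to\one_K$ and $e^{-W}\to\one_L$ gives \eqref{eq:main}.

\begin{remark}[Related arguments]
Adding transport potentials and then applying a determinant inequality is Barthe's method for the Brascamp--Lieb inequality \cite{Bar}. Valdimarsson \cite{Val} combined it with Caffarelli-type bounds. The determinant inequality in \eqref{eq:key} is the correlation inequality for quadratic $U$ and $W$, the case to which Milman \cite{Mil} reduces Theorem \ref{thm:Royen}. Caffarelli's theorem was used in \cite{CE} to prove Theorem \ref{thm:Royen} when one of the sets is an ellipsoid. With real Brenier potentials the computation \eqref{eq:key} breaks down, because the exponent $|x+\nabla g_U+\nabla g_W|^2$ contains a cross term whose sign is not controlled. In \eqref{eq:MA} the exponent is linear in $\varphi$. Accordingly, our argument does not reprove Theorem \ref{thm:Royen} for real Gaussian measures.
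\end{remark}

\subsection{Correlation of plurisubharmonic functions}
We turn to the consequences of Theorem \ref{thm:main}. The first contains both Theorem \ref{thm:BC} and the complex form of Harg\'e's inequality.

\begin{theorem}
\label{thm:functions}
Let $U,W\not\equiv-\infty$ be circled psh functions on $\C^n$, and let $a,b:\R\to\R$ be both non-decreasing or both non-increasing. Then
\begin{equation}
\label{eq:functions}
\int a(U)\,b(W)\diff\gamma\ge\int a(U)\diff\gamma\int b(W)\diff\gamma,
\end{equation}
provided that $a,b\ge0$ or that the three integrands are integrable. Moreover, for every balanced pseudoconvex domain $K$ and every psh function $g\in L^1(\gamma)$,
\begin{equation}
\label{eq:Harge}
\frac1{\gamma(K)}\int_Kg\diff\gamma\le\int g\diff\gamma .
\end{equation}
\end{theorem}

\begin{proof}
By Theorem \ref{thm:main} the events $\{U<s\}$ and $\{W<t\}$ are positively correlated for all $s,t$. Taking limits and complements, so are $\{a(U)>s\}$ and $\{b(W)>t\}$. Integrating over $s$ and $t$ gives \eqref{eq:functions}. In \eqref{eq:Harge} we may replace $g$ by its average over the circle action, which is circled and psh. We then apply \eqref{eq:functions} with $U=g$, $a(t)=t$, $W=h_K$ and $b=\one_{[1,\infty)}$.
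\end{proof}

\subsection{Polynomials and Gaussian chaos}
Unlike convexity, plurisubharmonicity is preserved by holomorphic maps. Theorem \ref{thm:main} therefore gives new information about convex sets too, for measures that are not Gaussian. For linear forms, inequality \eqref{eq:Sidak} below is the complex version of the Khatri--\v Sid\'ak inequality \cite{Kha,Sid}.

\begin{theorem}
\label{thm:poly}
Let $P_1,\dots,P_N$ be nonconstant homogeneous holomorphic polynomials on $\C^n$.
\begin{enumerate}[(i)]
\item For all $t_1,\dots,t_N>0$,
\begin{equation}
\label{eq:Sidak}
\gamma\big(|P_1|<t_1,\dots,|P_N|<t_N\big)\ge\prod_{j=1}^N\gamma\big(|P_j|<t_j\big).
\end{equation}
When $N=2$, equality holds if and only if $P_1$ and $P_2$ involve disjoint sets of variables in some unitary coordinates.
\item If the $P_j$ have the same degree and $\mu$ is the image of $\gamma$ under $P=(P_1,\dots,P_N)$, then $\mu(K\cap L)\ge\mu(K)\mu(L)$ for all balanced pseudoconvex domains $K,L\subset\C^N$.
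\end{enumerate}
\end{theorem}

\begin{proof}
The functions $|P_j|$ are circled and psh. In (ii), so are $h_K\circ P$ and $h_L\circ P$. Both inequalities follow from \eqref{eq:main}, applied repeatedly in the case of (i). If $\{|P_1|<t_1\}$ is invariant under translations by a complex subspace, then by Liouville's theorem so is $P_1$, first on this open set and hence everywhere. The same holds for $P_2$, which gives the equality statement.
\end{proof}

In the same way, since the spectral radius $r$ is psh \cite{Ves}, any two jointly complex Gaussian centered square matrices $X,Y$ satisfy
\[
\mathbb P\big(r(X)<s,\ r(Y)<t\big)\ge\mathbb P\big(r(X)<s\big)\,\mathbb P\big(r(Y)<t\big).
\]

\subsection{Weighted symmetries}
Holomorphic invariance also lets us change the circle action.

\begin{theorem}
\label{thm:weighted}
Let $d_1,\dots,d_n$ be positive integers, and let $U,W$ be psh functions on $\C^n$ which are invariant under $z\mapsto(e^{id_1\theta}z_1,\dots,e^{id_n\theta}z_n)$ for all $\theta\in\R$. Then
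\[
\gamma(U<0,\ W<0)\ge\gamma(U<0)\,\gamma(W<0).
\]
\end{theorem}

\begin{proof}
We may assume $U,W\not\equiv-\infty$. Convolution with radial mollifiers produces smooth invariant psh functions decreasing to $U$ and $W$, so we may also assume that $U,W$ are smooth. Define $T_N:\C^{n\times N}\to\C^n$ by
\[
T_N(w)_j:=(N\,d_j!)^{-1/2}\sum_{l=1}^Nw_{jl}^{d_j}.
\]
Then $U\circ T_N$ and $W\circ T_N$ are circled and psh. By the central limit theorem, the image of the standard Gaussian measure under $T_N$ converges weakly to $\gamma$. Hence \eqref{eq:functions} holds for $U$ and $W$ whenever $a=b$ is bounded, continuous and non-increasing. It remains to let $a$ increase to $\one_{(-\infty,0)}$.
\end{proof}

For example, take $d_j=j$, and consider the polynomial $\zeta^n+z_1\zeta^{n-1}+\dots+z_n$ with independent Gaussian coefficients. The largest modulus of a root is positively correlated with the modulus of the discriminant.

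\subsection*{Organization of paper}
Section \ref{sec:trace} constructs the potential and proves the trace bound. Section \ref{sec:contraction} completes the proof of Theorem \ref{thm:potential}, and Section \ref{sec:correlation} proves Theorem \ref{thm:main}. The computations and standard estimates used along the way are collected in Section \ref{sec:appendix}. Apart from basic facts about psh functions and linear elliptic equations, the proofs rely on two results: Yau's theorem, and the interior $C^{2,\alpha}$ estimate for the complex Monge--Amp\`ere equation.

\section{The Laplacian of the complex transport potential}
\label{sec:trace}
Given a smooth circled function $\varphi$ with $\Hc\varphi\succ0$, we write
\begin{equation}
\label{eq:notation}
A:=\Hc\varphi,\qquad B:=A^{-1},\qquad \Lop f:=\Tr[B\,\Hc f]-\Eu f .
\end{equation}
The operator $\Lop$ is the linearization of $\log\MA$ at $\varphi$. We denote by $A_j$ and $A_{\bar j}=A_j^*$ the entrywise derivatives of $A$ in $z_j$ and $\bar z_j$.

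We first give the formal argument. It parallels the one in \cite{DS}, and it is a weighted version of the classical Laplacian estimate of Aubin and Yau \cite{Yau}. Equation \eqref{eq:MA} reads
\begin{equation}
\label{eq:logMA}
\log\det A=\Eu\varphi-V+n\log\pi .
\end{equation}
Applying $\Lc$, and using $\Lc\Eu\varphi=\Eu\Lc\varphi+\Lc\varphi$, we find
\[
\Lop\Lc\varphi=\Lc\varphi-\Lc V+\sum_{j=1}^n\Tr[BA_jBA_j^*].
\]
The last sum is nonnegative, and the left-hand side is nonpositive at a maximum point of $\Lc\varphi$. So $\Lc\varphi\le\Lc V$ at such a point. However, we know neither that a solution exists nor that the maximum is attained. We deal with both issues by working on projective spaces of growing dimension.

\begin{theorem}
\label{thm:trace}
If $V$ is admissible, then $e^{-V}$ has a complex transport potential $\varphi$ with
\begin{equation}
\label{eq:trace}
\Lc\varphi\le\sup\Lc V\qquad\text{and}\qquad\int\Tr B\;e^{-V}\diff z<\infty .
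\end{equation}
\end{theorem}

The statement is invariant under dilations of $\C^n$, so we assume that $\lambda=1$ in Definition \ref{def:potential}. Then
\[
\pi^ne^{-V}=\frac{e^{-G-|z|^2}}{Z},\qquad Z:=\int e^{-G}\diff\gamma,
\]
where $G$ is smooth, circled and compactly supported.

We use Yau's theorem \cite{Yau} in the following form. Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $N$, and let $f>0$ be smooth with $\int f\omega^N=\int\omega^N$. Then there is a unique smooth $v$ with $\int v\,\omega^N=0$, $\omega+i\partial\bar\partial v>0$ and $(\omega+i\partial\bar\partial v)^N=f\omega^N$. The weight in \eqref{eq:MA} will come from symmetry reduction, as in the Calabi ansatz.

\begin{proposition}
\label{prop:approx}
For each integer $m\ge2$ there are a smooth circled function $\varphi_m$ on $\C^n$ with $\varphi_m(0)=0$, and constants $C_m,Z_m>0$, with the following properties. We have $Z_m\to Z$, the function $\beta_m:=1-\Eu\varphi_m/m$ takes values in $(0,1]$, and
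\begin{equation}
\label{eq:MAm}
\beta_m^m\det\Hc\varphi_m=\pi^ne^{-V_m}:=\frac{e^{-G}}{Z_m}\Big(1+\frac{|z|^2}m\Big)^{-(n+m+1)},
\end{equation}
\begin{equation}
\label{eq:decay}
\frac{1}{C_m(1+|z|^2)^2}\Id\preceq\Hc\varphi_m\preceq\frac{C_m}{1+|z|^2}\Id .
\end{equation}
\end{proposition}

\begin{proof}
Let $X=\C\mathbb P^{n+m}$, with homogeneous coordinates $[z:w]$, where $z\in\C^n$ and $w\in\C^{m+1}$. Let $\omega=i\partial\bar\partial\log(|z|^2+|w|^2)$. Define
\[
G_m([z:w]):=G\big(\sqrt m\,z/|w|\big),
\]
with $G_m:=0$ on $\{w=0\}$. This is well defined because $G$ is circled, and it is smooth because $G$ has compact support. Let $Z_m$ be the average of $e^{-G_m}$ with respect to $\omega^{n+m}$. This average can be computed by taking $(z,w)$ to be a standard Gaussian vector. Then $|w|^2/m\to1$ in probability, so $Z_m\to Z$.

Let $v$ be given by Yau's theorem with $f=e^{-G_m}/Z_m$. By uniqueness, $v$ is invariant under the unitary group acting on $w$. Hence $v([z:w])=v_0(z/|w|)$ for $w\ne0$, where $v_0(z):=v([z:1:0:\dots:0])$ is smooth and circled. Put $\psi:=\log(1+|z|^2)+v_0$. In the chart $w=(1,w')$, with $w'\in\C^m$, the form $\omega+i\partial\bar\partial v$ has the potential
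\[
\log(1+|w'|^2)+\psi\Big(\frac z{\sqrt{1+|w'|^2}}\Big)=\psi(z)+\big(1-\Eu\psi(z)\big)|w'|^2+O(|w'|^4).
\]
At $w'=0$ its complex Hessian is block diagonal, with blocks $\Hc\psi$ and $(1-\Eu\psi)\Id_m$. Both blocks are positive definite. At the same point the determinant of the matrix of $\omega$ is $(1+|z|^2)^{-(n+m+1)}$. Yau's equation therefore gives
\[
(1-\Eu\psi)^m\det\Hc\psi=\frac{e^{-G(\sqrt m z)}}{Z_m}(1+|z|^2)^{-(n+m+1)} .
\]
Set $\varphi_m(z):=m\big(\psi(z/\sqrt m)-\psi(0)\big)$. Then \eqref{eq:MAm} holds and $\beta_m>0$, while $\beta_m\le1$ by Lemma \ref{lem:circled}. Finally, any two K\"ahler metrics on $X$ are comparable. So $\Hc\psi$ is comparable to $\Hc\log(1+|z|^2)$, whose eigenvalues lie between $(1+|z|^2)^{-2}$ and $(1+|z|^2)^{-1}$. This gives \eqref{eq:decay}.
\end{proof}

We have no control on $C_m$. The next two estimates, however, are uniform in $m$.

\begin{lemma}
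\label{lem:trace_m}
We have $\Lc\varphi_m\le\sup\Lc V+n(n+1)/m$.
\end{lemma}

\begin{proof}
We use the notation \eqref{eq:notation} for $\varphi=\varphi_m$, and write $\beta=\beta_m$. Taking logarithms in \eqref{eq:MAm} and applying $\Lc$ gives
\[
\Tr[B\,\Hc\Lc\varphi]-\frac{\Eu\Lc\varphi}{\beta}+\Lc V_m=\frac{\Lc\varphi}\beta+\sum_{j=1}^n\Tr[BA_jBA_j^*]+\frac m{\beta^2}\sum_{j=1}^n\Big|\frac{\partial\beta}{\partial z_j}\Big|^2 .
\]
Since $0<\beta\le1$, the right-hand side is at least $\Lc\varphi$. By \eqref{eq:decay}, the function $\Lc\varphi$ is positive and tends to zero at infinity, so it attains its maximum. At a maximum point the first term on the left is nonpositive and the second vanishes. Hence $\max\Lc\varphi\le\sup\Lc V_m$. To conclude, note that $\Lc\log(1+|z|^2/m)\le n/m$, so that
\[
\Lc V_m\le\Lc G+\frac{n(n+m+1)}m=\Lc V+\frac{n(n+1)}m.\qedhere
\]
\end{proof}

\begin{lemma}
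\label{lem:inverse_m}
We have $\sup_m\int\beta_m\Tr[(\Hc\varphi_m)^{-1}]\,e^{-V_m}\diff z<\infty$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:div2} with $\varphi=\varphi_m$, $\Theta(t)=(1-t/m)^{m+1}$ and $f=|z|^2$. It expresses
\[
\Big(\beta_m\Tr[(\Hc\varphi_m)^{-1}]-\frac{m+1}m|z|^2\Big)e^{-V_m}
\]
as the divergence of a vector field. By \eqref{eq:MAm} and \eqref{eq:decay}, this field is $O(|z|^{5-2(n+m+1)})$. Its flux through the sphere of radius $r$ is thus $O(r^{2-2m})$, which tends to zero. So the integral in the statement equals $\frac{m+1}m\int|z|^2e^{-V_m}\diff z$. This is bounded in $m$, because $G$ is bounded, $Z_m\to Z$, and
\[
\int_0^\infty s^n\Big(1+\frac sm\Big)^{-(n+m+1)}\diff s=\frac{n!\,m^{n+1}}{m(m+1)\cdots(m+n)}\le n!\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
By Lemma \ref{lem:trace_m} and Lemma \ref{lem:circled}, there is a constant $M$ such that
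\[
\Lc\varphi_m\le M,\qquad 0\le\varphi_m\le M|z|^2,\qquad 0\le\Eu\varphi_m\le M|z|^2\qquad\text{for all }m.
\]
Equation \eqref{eq:MAm} has the form $\log\det\Hc\varphi_m=R_m(z,\Eu\varphi_m)$, where
\[
R_m(z,t):=n\log\pi-V_m(z)-m\log(1-t/m)\longrightarrow n\log\pi-V(z)+t
\]
locally uniformly with all derivatives. By Lemma \ref{lem:compact}, a subsequence of $(\varphi_m)$ converges in $C^\infty_{\rm loc}$ to a circled psh solution $\varphi$ of \eqref{eq:logMA}. In particular $\Hc\varphi\succ0$. The first bound in \eqref{eq:trace} follows from Lemma \ref{lem:trace_m}. Since $\beta_m\to1$ pointwise, the second follows from Lemma \ref{lem:inverse_m} and Fatou's lemma.
\end{proof}

\section{The contraction estimate}
\label{sec:contraction}
We now prove the lower bound on $\Hc\varphi$, in the form of an upper bound on $B$. The differential inequality behind it is of Chern--Lu type \cite{Lu}. Instead of looking for a maximum point we integrate the inequality, in the spirit of Kolesnikov's approach to Caffarelli's theorem \cite{Kol}.

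For the rest of the paper, fix a smooth convex function $H:\R\to[0,\infty)$ with $H=0$ on $(-\infty,0]$ and $0<H'\le1$ on $(0,\infty)$.

\begin{proof}[Proof of Theorem \ref{thm:potential}]
Let $\varphi$ be the potential given by Theorem \ref{thm:trace}. It satisfies (i). Suppose that $\Hc V\succeq\kappa\Id$. Fix a unit vector $\xi\in\C^n$, and set
\[
u:=\xi^*B\xi,\qquad\eta:=B\xi .
\]
We must show that $\kappa u\le1$. Since $|\eta|\ge\xi^*\eta=u$, Lemma \ref{lem:Bochner} gives
\[
\Lop\log u\ge\frac{\eta^*(\Hc V)\eta}u-1\ge\kappa u-1 .
\]
Let $f:=H(\log(\kappa u))$. As $H$ is convex and non-decreasing,
\begin{equation}
\label{eq:Lf}
\Lop f\ge H'(\log(\kappa u))\,(\kappa u-1)\ge0 .
\end{equation}
The middle term is strictly positive wherever $\kappa u>1$.

The trace bound controls the growth of $f$. Put $M:=\sup\Lc V$, which is finite because $V$ is admissible. All eigenvalues of $A$ are at most $M$, and $\det A=\pi^ne^{\Eu\varphi-V}\ge\pi^ne^{-V}$ by Lemma \ref{lem:circled}. Therefore
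\[
u\le\frac{M^{n-1}}{\det A}\le\pi^{-n}M^{n-1}e^{V},\qquad\text{and so}\qquad0\le f\le C(1+|z|^2).
\]
By \eqref{eq:trace}, Lemma \ref{lem:integration} applies and gives $\int\Lop f\,e^{-V}\diff z=0$. In view of \eqref{eq:Lf}, the open set $\{\kappa u>1\}$ is empty.
\end{proof}

\section{Correlation}
\label{sec:correlation}
We first prove the two facts used in \eqref{eq:key}. We then pass to the limit in the potentials themselves, which gives an exact formula for the deficit in \eqref{eq:main}. The cases of equality are read off from this formula.

\subsection{Total mass and determinants}
The first lemma is an instance of the Duistermaat--Heckman principle \cite{DH}.

\begin{lemma}
\label{lem:mass}
If $g$ is a smooth circled psh function on $\C^n$ with bounded Laplacian, then
\[
\int\det(\Id+\Hc g)\,e^{-\Eu g}\diff\gamma=1 .
\]
\end{lemma}

\begin{proof}
For $t\in[0,1]$ let $\varphi_t:=|z|^2+tg$, and let $B_t,\Lop_t$ be defined from $\varphi_t$ by \eqref{eq:notation}. Then $\partial_t\MA(\varphi_t)=\MA(\varphi_t)\,\Lop_tg$. By Lemma \ref{lem:circled} we have, uniformly in $t$,
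\[
B_t\preceq\Id,\qquad\MA(\varphi_t)\le Ce^{-|z|^2},\qquad|g|+|\Lop_tg|\le C(1+|z|^2).
\]
So we may differentiate under the integral sign, and Lemma \ref{lem:integration} shows that $\int\MA(\varphi_t)\diff z$ does not depend on $t$. At $t=0$ it equals one.
\end{proof}

\begin{lemma}
\label{lem:det}
For Hermitian matrices $S,T\succeq0$ we have $\det(\Id+S+T)\le\det(\Id+S)\det(\Id+T)$, with equality only if $ST=0$.
\end{lemma}

\begin{proof}
We have
\[
\det(\Id+S+T)=\det(\Id+S)\det\big(\Id+T^{1/2}(\Id+S)^{-1}T^{1/2}\big)
\]
and $T^{1/2}(\Id+S)^{-1}T^{1/2}\preceq T$. This gives the inequality. Equality forces $T^{1/2}(\Id-(\Id+S)^{-1})T^{1/2}=0$. The matrix $\Id-(\Id+S)^{-1}$ is positive semidefinite and has the same kernel as $S$, so $ST=0$.
\end{proof}

\subsection{The potential of a domain}
Let $K$ be a balanced pseudoconvex domain. By Lemma \ref{lem:approx_domain}, there are smooth circled psh functions $U_m\ge0$ such that:
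\begin{itemize}
\item $U_m-|z|^2$ is constant outside a ball;
\item on each compact subset of $K$, we have $U_m=0$ for all large $m$;
\item $U_m\to\infty$ pointwise on $\C^n\setminus K$.
\end{itemize}
In particular $Z_{U_m}=\int e^{-U_m}\diff\gamma\to\gamma(K)>0$. Apply Theorem \ref{thm:potential} to $V=|z|^2+U_m+\log(\pi^nZ_{U_m})$, with $\kappa=1$. We obtain smooth circled psh functions $g_m$ on $\C^n$ with bounded Laplacian, which we normalize by $g_m(0)=0$, such that
\begin{equation}
\label{eq:gm}
\det(\Id+\Hc g_m)\,e^{-\Eu g_m}=\frac{e^{-U_m}}{Z_{U_m}} .
\end{equation}

\begin{proposition}
\label{prop:domain}
Every subsequence of $(g_m)$ has a further subsequence converging in $C^\infty_{\rm loc}(K)$. The limit $g_K$ is circled and psh, and
\begin{equation}
\label{eq:gK}
\det(\Id+\Hc g_K)\,e^{-\Eu g_K}=\frac1{\gamma(K)}\qquad\text{in }K .
\end{equation}
\end{proposition}

\begin{proof}
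By Lemma \ref{lem:compact}, applied to $|z|^2+g_m$, it is enough to bound $g_m$ and $\Lc g_m$ locally uniformly in $K$. We use Lemma \ref{lem:circled} throughout. In particular $g_m\ge0$, and $\Eu g_m$ is nonnegative and non-decreasing along rays. Let $c:=\inf_mZ_{U_m}>0$. Since $\Tr S\le\det(\Id+S)$ for $S\succeq0$, equation \eqref{eq:gm} gives
\begin{equation}
\label{eq:Lap_gm}
\Lc g_m\le c^{-1}e^{\Eu g_m}.
\end{equation}

\noindent\textbf{Step 1: near the origin.} For a unit vector $e$, the function $y(s):=\Eu g_m(\sqrt s\,e)$ satisfies $y(0)=0$ and $y'\le c^{-1}e^y$. Hence $e^{-y(s)}\ge1-s/c$. On the ball of radius $r:=\sqrt{c/2}$ we therefore have $\Lc g_m\le2/c$, and so $g_m\le1$. Outside this ball, the monotonicity of $y$ gives
\begin{equation}
\label{eq:g_by_Eg}
g_m(z)\le1+\Eu g_m(z)\log(|z|^2/r^2).
\end{equation}

\noindent\textbf{Step 2: on compact subsets of $K$.} The potential $\varphi=|z|^2+g_m$ satisfies $\Lop\varphi=n-\Eu\varphi$. By Lemma \ref{lem:integration}, $\int\Eu\varphi\,\MA(\varphi)\diff z=n$. Since $Z_{U_m}\le1$, it follows that
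\[
\int\Eu g_m\,e^{-U_m}\diff\gamma\le n .
\]
So $(\Eu g_m)$ is bounded in $L^1_{\rm loc}(K)$. By Step 1, so is $(g_m)$. The functions $g_m$ are nonnegative and subharmonic, so they are locally uniformly bounded in $K$. For $\delta>0$ we have
\[
2\log(1+\delta)\,\Eu g_m(z)\le g_m((1+\delta)z),
\]
so the functions $\Eu g_m$ are locally uniformly bounded in $K$ too. By \eqref{eq:Lap_gm}, so are the $\Lc g_m$.
\end{proof}

Let $L$ be a second balanced pseudoconvex domain, and denote the corresponding sequences by $W_m$ and $\tilde g_m$. We pass to a subsequence along which $g_m\to g_K$ in $K$ and $\tilde g_m\to g_L$ in $L$.

\begin{theorem}[Deficit formula]
\label{thm:deficit}
With $S:=\Hc g_K$ and $T:=\Hc g_L$,
\begin{equation}
\label{eq:deficit}
\frac{\gamma(K\cap L)}{\gamma(K)\gamma(L)}-1=\int_{K\cap L}\Big[\det(\Id+S)\det(\Id+T)-\det(\Id+S+T)\Big]e^{-\Eu g_K-\Eu g_L}\diff\gamma .
\end{equation}
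\end{theorem}

\begin{proof}
By Lemma \ref{lem:mass}, the function
\[
\det(\Id+\Hc g_m+\Hc\tilde g_m)\,e^{-\Eu g_m-\Eu\tilde g_m}
\]
has integral one with respect to $\gamma$. By Lemma \ref{lem:det} and \eqref{eq:gm}, it is at most $e^{-U_m-W_m}/(Z_{U_m}Z_{W_m})$. It is therefore uniformly bounded, and it tends to zero outside $K\cap L$. Dominated convergence gives
\[
\int_{K\cap L}\det(\Id+S+T)\,e^{-\Eu g_K-\Eu g_L}\diff\gamma=1 .
\]
On the other hand, \eqref{eq:gK} shows that $\det(\Id+S)\det(\Id+T)\,e^{-\Eu g_K-\Eu g_L}$ equals $1/(\gamma(K)\gamma(L))$ on $K\cap L$.
\end{proof}

\subsection{The cases of equality}
The Hessian of $g_K$ at the origin detects the directions in which $K$ is a cylinder.

\begin{proposition}
\label{prop:cylinder}
If $\xi\in\C^n$ satisfies $\Hc g_K(0)\,\xi=0$, then $K+\C\bar\xi=K$.
\end{proposition}

\begin{proof}
We may assume $|\xi|=1$. Use the notation \eqref{eq:notation} for $\varphi=|z|^2+g_K$ on $K$. By \eqref{eq:gK}, this function solves \eqref{eq:logMA} with $\Hc V=\Id$. Since $B\preceq\Id$, the function $u:=\xi^*B\xi$ satisfies $u\le1$, and $u(0)=1$. By Lemma \ref{lem:Bochner},
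\[
\Lop u\ge|B\xi|^2-u\ge u^2-u\ge-(1-u).
\]
Thus $w:=1-u$ is nonnegative, vanishes at the origin, and satisfies $\Lop w-w\le0$. As $K$ is connected, the strong maximum principle \cite[Theorem 3.5]{GT} gives $w\equiv0$. Because $\Id-B\succeq0$, this means that $B\xi=\xi$ throughout $K$.

Now let $B_m:=(\Id+\Hc g_m)^{-1}$ and $\nu_m:=\MA(|z|^2+g_m)$. By \eqref{eq:div1} with $\Theta(t)=e^{-t}$,
\[
\sum_{k=1}^n\frac{\partial}{\partial\bar z_k}\big(\nu_m\,(B_m\xi)_k\big)=-\nu_m\sum_{k=1}^n\xi_kz_k\qquad\text{on }\C^n .
\]
We have $B_m\preceq\Id$ and $\nu_m\le Ce^{-|z|^2}$. Moreover $\nu_m$ converges pointwise to a positive multiple of $\one_Ke^{-|z|^2}$, and $B_m\xi\to\xi$ on $K$. Passing to the limit in the sense of distributions on $\C^n$, we get
\[
\sum_{k=1}^n\xi_k\frac{\partial}{\partial\bar z_k}\big(\one_Ke^{-|z|^2}\big)=-\one_Ke^{-|z|^2}\sum_{k=1}^n\xi_kz_k,
\qquad\text{that is,}\qquad\sum_{k=1}^n\xi_k\frac{\partial\one_K}{\partial\bar z_k}=0 .
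\]
Since $\one_K$ is real, its derivative along every $v\in\C\bar\xi$ vanishes. So $K+v$ and $K$ agree up to a null set. By scaling, the same holds for $tK=\{h_K<t\}$ for every $t>0$. Hence $h_K(\cdot+v)=h_K$ almost everywhere. Two psh functions that agree almost everywhere are equal, so $K+v=K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:det} the integrand in \eqref{eq:deficit} is nonnegative. This proves \eqref{eq:main}.

If $K+F^\perp=K$ and $L+F=L$, then $K$ and $L$ are independent under $\gamma$, so equality holds. Conversely, suppose that equality holds. The integrand in \eqref{eq:deficit} is continuous, so it vanishes at the origin, which lies in the open set $K\cap L$. By Lemma \ref{lem:det}, $S(0)T(0)=0$. Let $F_0$ be the range of $S(0)$. Then $F_0^\perp=\ker S(0)$ and $F_0\subset\ker T(0)$. Let $F$ be the complex conjugate of $F_0$. Proposition \ref{prop:cylinder}, applied to $K$ and to $L$, gives $K+F^\perp=K$ and $L+F=L$.
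\end{proof}

\section{Appendix}
\label{sec:appendix}

\subsection{Circled functions and integration by parts}

\begin{lemma}
\label{lem:circled}
Let $f$ be a smooth circled real function on a balanced domain. Then
\[
\Eu f=\sum_jz_jf_j\qquad\text{and}\qquad\Hc\Eu f=\Eu\Hc f+\Hc f .
\]
For a unit vector $e$, the function $y(s):=\Eu f(\sqrt s\,e)$ satisfies
\[
y(0)=0,\qquad y'(s)=\sum_{j,k}f_{j\bar k}(\sqrt s\,e)\,e_j\bar e_k,\qquad f(\sqrt s\,e)=f(0)+\int_0^sy(t)\frac{\diff t}t .
\]
In particular, if $f$ is psh, then $0\le y'\le\Lc f$. If in addition $\Lc f\le M$, then $0\le\Eu f\le M|z|^2$ and $0\le f-f(0)\le M|z|^2$.
\end{lemma}

\begin{proof}
Differentiating $f(e^{i\theta}z)=f(z)$ in $\theta$ shows that $\sum_jz_jf_j$ is real. The second identity is the commutation relation between $\frac12x\cdot\nabla$ and second derivatives. For the rest, write $f(\zeta e)=q(|\zeta|^2)$. Then $y(s)=sq'(s)$, and $\partial_\zeta\partial_{\bar\zeta}f(\zeta e)=(sq')'$ at $s=|\zeta|^2$.
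\end{proof}

In the next two lemmas $\varphi$ is a smooth circled function on $\C^n$ with $\Hc\varphi\succ0$, and we use the notation \eqref{eq:notation}.

\begin{lemma}
\label{lem:div}
Let $\Theta$ be smooth on an interval containing the range of $\Eu\varphi$. Then for each $j$,
\begin{equation}
\label{eq:div1}
\sum_k\frac\partial{\partial\bar z_k}\big(\Theta(\Eu\varphi)\det A\;B_{kj}\big)=\Theta'(\Eu\varphi)\det A\;z_j .
\end{equation}
Consequently, for every smooth real $f$,
\begin{equation}
\label{eq:div2}
\det A\,\Big(\Theta(\Eu\varphi)\Tr[B\,\Hc f]+\Theta'(\Eu\varphi)\Eu f\Big)=\Rea\sum_{j,k}\frac\partial{\partial\bar z_k}\big(\Theta(\Eu\varphi)\det A\;B_{kj}f_j\big).
\end{equation}
\end{lemma}

\begin{proof}
The number $\det A\,B_{kj}$ is the cofactor of $A_{jk}=\partial\varphi_j/\partial\bar z_k$. Piola's identity therefore gives $\sum_k\partial(\det A\,B_{kj})/\partial\bar z_k=0$. Also $\partial\Eu\varphi/\partial\bar z_k=\sum_lz_lA_{lk}$, and $\sum_kA_{lk}B_{kj}=\delta_{lj}$. This proves \eqref{eq:div1}, and \eqref{eq:div2} follows by the product rule.
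\end{proof}

\begin{lemma}
\label{lem:integration}
Let $\diff\nu:=\MA(\varphi)\diff z$, and assume that $\int(1+|z|^2+\Tr B)\diff\nu<\infty$. Let $f$ be smooth and real, with $|f|\le C(1+|z|^2)$. If $\Lop f$ is nonnegative or $\nu$-integrable, then $\int\Lop f\diff\nu=0$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, real and compactly supported. By \eqref{eq:div2} with $\Theta(t)=e^{-t}$, and since $B$ is Hermitian,
\[
\int\chi\,\Lop f\diff\nu=-\Rea\int\sum_{j,k}B_{kj}f_j\chi_{\bar k}\diff\nu=\int f\,\Lop\chi\diff\nu .
\]
Take $\chi_r(z)=\chi_1(z/r)$ for $r\ge1$, where $\chi_1$ is radially non-increasing, equals one on the unit ball, and vanishes for $|z|\ge2$. Then
\[
|f\,\Lop\chi_r|\le Cr^2\big(1+r^{-2}\Tr B\big)\one_{\{r\le|z|\le2r\}}\le C\big(|z|^2+\Tr B\big)\one_{\{|z|\ge r\}} .
\]
The integral of the right-hand side tends to zero as $r\to\infty$. We conclude by monotone or dominated convergence.
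\end{proof}

\subsection{A Chern--Lu inequality}

\begin{lemma}
\label{lem:Bochner}
Let $\varphi$ be a smooth circled solution of \eqref{eq:logMA} on a balanced domain, with $\Hc\varphi\succ0$. For a fixed $\xi\ne0$, put $u:=\xi^*B\xi$ and $\eta:=B\xi$. Then
\[
\Lop u\ge\eta^*(\Hc V)\eta-u\qquad\text{and}\qquad\Lop\log u\ge\frac{\eta^*(\Hc V)\eta}u-1 .
\]
\end{lemma}

\begin{proof}
Differentiating $B=A^{-1}$ gives $u_p=-\eta^*A_p\eta$ and $\Eu u=-\eta^*(\Eu A)\eta$, as well as
\begin{equation}
\label{eq:upq}
u_{p\bar q}=(A_q\eta)^*B(A_p\eta)+\eta^*A_pBA_{\bar q}\eta-\eta^*A_{p\bar q}\eta .
\end{equation}
Fix a point. With $\eta$ frozen at that point, let $D:=\sum_j\bar\eta_j\,\partial/\partial z_j$ and $\bar D:=\sum_k\eta_k\,\partial/\partial\bar z_k$. Since the derivatives of $\varphi$ commute,
\[
(\eta^*A_p)_k=(DA)_{pk},\qquad(A_{\bar q}\eta)_l=(\bar DA)_{lq},\qquad\eta^*A_{p\bar q}\eta=(D\bar DA)_{pq}.
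\]
Multiply \eqref{eq:upq} by $B_{qp}$ and sum over $p,q$. With $Q:=\sum_{p,q}B_{qp}(A_q\eta)^*B(A_p\eta)$, we obtain
\[
\Tr[B\,\Hc u]=Q+\Tr[B\,(DA)\,B\,(\bar DA)]-\Tr[B\,D\bar DA]=Q-D\bar D\log\det A .
\]
By \eqref{eq:logMA}, Lemma \ref{lem:circled}, and the identity $\eta^*A\eta=u$,
\[
D\bar D\log\det A=\eta^*(\Eu A+A-\Hc V)\eta=-\Eu u+u-\eta^*(\Hc V)\eta .
\]
Hence
\begin{equation}
\label{eq:Lu}
\Lop u=Q+\eta^*(\Hc V)\eta-u .
\end{equation}
Write $B_{qp}=\sum_r\bar c_{rq}c_{rp}$, and put $y_r:=\sum_pc_{rp}A_p\eta$. Then $Q=\sum_ry_r^*By_r\ge0$, which gives the first inequality. By the Cauchy--Schwarz inequality,
\[
\sum_{p,q}B_{qp}u_pu_{\bar q}=\sum_r|\xi^*By_r|^2\le uQ .
\]
Since $\Lop\log u=u^{-1}\Lop u-u^{-2}\sum_{p,q}B_{qp}u_pu_{\bar q}$, the second inequality also follows from \eqref{eq:Lu}.
\end{proof}

\subsection{Compactness and approximation}
We use the following interior estimate of Evans--Krylov type \cite{Wan}. Let $\varphi$ be smooth and psh on a ball, and suppose that $|\varphi|$, $\Delta\varphi$, and the $C^{0,1/2}$ norm of $\log\det\Hc\varphi$ are at most $\Lambda$. Then $\|\varphi\|_{C^{2,\alpha}}\le C$ on the concentric ball of half the radius. Here $\alpha\in(0,1)$ and $C$ depend only on $n$, $\Lambda$ and the radius.

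\begin{lemma}
\label{lem:compact}
Let $\Omega\subset\C^n$ be open, and let $\varphi_m$ be smooth psh functions such that $\varphi_m$ and $\Lc\varphi_m$ are locally uniformly bounded in $\Omega$. Suppose that
\[
\log\det\Hc\varphi_m=R_m(z,\Eu\varphi_m),
\]
where the smooth functions $R_m$ are defined on sets exhausting $\Omega\times\R$ and converge in $C^\infty_{\rm loc}(\Omega\times\R)$. Then a subsequence of $(\varphi_m)$ converges in $C^\infty_{\rm loc}(\Omega)$.
\end{lemma}

\begin{proof}
The $W^{2,p}$ estimates for the Laplacian \cite[Chapter 9]{GT} bound $\varphi_m$ in $C^{1,1/2}_{\rm loc}$. So $\log\det\Hc\varphi_m$ is bounded in $C^{0,1/2}_{\rm loc}$, and the estimate just quoted bounds $\varphi_m$ in $C^{2,\alpha}_{\rm loc}$. The eigenvalues of $\Hc\varphi_m$ are locally bounded above, and their product is locally bounded below. The linearized equations are therefore locally uniformly elliptic. Differentiating the equation and applying the Schauder estimates \cite[Chapter 6]{GT} repeatedly, we bound all derivatives. The Arzel\`a--Ascoli theorem completes the proof.
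\end{proof}

\begin{lemma}
\label{lem:approx_domain}
Let $K$ be a balanced pseudoconvex domain. There are smooth circled psh functions $U_m\ge0$ on $\C^n$, each equal to $|z|^2-m^2$ outside a ball, such that $U_m\to\infty$ pointwise outside $K$, and $U_m=0$ on any given compact subset of $K$ for all large $m$.
\end{lemma}

\begin{proof}
Let $h_m$ be the convolution of $h_K$ with a radial mollifier at scale $1/m$. These functions are smooth, circled and psh. They decrease to $h_K$, and they grow at most linearly because $h_K\le C|z|$. Let $\rho$ be a smooth convex function with $\rho(t)=\max(t,0)$ for $|t|\ge1$. The regularized maximum $M(a,b):=b+\rho(a-b)$ is smooth, convex, and non-decreasing in each variable. It is at least $\max(a,b)$, with equality when $|a-b|\ge1$. Set
\[
U_m:=M\Big(H\big(m(h_m-1)+\sqrt m\big),\ |z|^2-m^2\Big).
\]
This function is smooth, circled, psh and nonnegative. It equals $|z|^2-m^2$ near infinity, because the first argument of $M$ grows at most linearly.

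Outside $K$ we have $h_m\ge1$, so $U_m\ge H(\sqrt m)\to\infty$. On a compact subset of $K$, upper semicontinuity gives $h_K<1-\delta$ for some $\delta>0$. The increasing open sets $\{h_m<1-\delta\}$ cover this compact set, so one of them contains it. For large $m$, the first argument of $M$ then vanishes there and the second is at most $-1$. Hence $U_m=0$ there.
\end{proof}

\end{document}
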